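# Approximate distances avoiding any number of failed vertices: polynomial stretch against an adaptive adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an undirected graph with $n$ vertices, $m$ edges and polynomially bounded positive integer weights. Its vertices and edges fail one after another, with no bound on their number. Each failure may be chosen by an adversary who sees the entire state of the data structure. At any moment the following query may be asked.

*Report an approximate distance between $u$ and $v$ in what is left of $G$.*

For every fixed $\epsilon\in(0,1/2]$ we give a randomized data structure with stretch $O(\epsilon^{-3}\log(1/\epsilon))$, total time $O(mn^{\epsilon})$ and query time $O(\log\log n)$. To our knowledge, the best published stretch against an adaptive adversary at this running time is $2^{\mathrm{poly}(1/\epsilon)}$. The main new tool is a fast cut-matching game that certifies a small diameter, robustly under failures, without recursion.

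## 1. Introduction

The distance oracle of Thorup and Zwick [22] has stretch $2k-1$ and size $O(kn^{1+1/k})$, and is built in $O(kmn^{1/k})$ expected time. An overhead of $n^\epsilon$ thus buys stretch $O(1/\epsilon)$. It is natural to ask how much of this trade-off remains when the network suffers failures.

In one model, at most $f$ elements are down at a time. Khanna and Baswana [17] showed that the size-stretch trade-off nearly survives one vertex failure in unweighted graphs. They asked about more failures, and named an understanding of every value of $f$ as the long-term goal. Duan, Gu and Ren [9] handled several vertex failures in superquadratic space. Haeupler, Long, Roeyskoe and Saranurak [13] obtained stretch $O(k^4)$, space $\tilde O(f^4n^{1+1/k})$ and query time $\tilde O(f^5n^{1/k})$ for edge failures. Long [20] gave compact constant-stretch oracles for vertex failures. The costs in this model grow polynomially with $f$.

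When failures accumulate without bound, the data structure must be updated as they occur. This is the *decremental* model. Suppose first that the failures are fixed in advance, that is, the adversary is *oblivious*. Then the static trade-off is almost attained: improving on Roditty and Zwick [21], Chechik [5] achieved stretch $(2+\epsilon)k-1$ in total time $mn^{1/k+o(1)}$.

These algorithms measure distances through a few random centers. An *adaptive* adversary, who reacts to what the algorithm does, can find a center and cut it off. Adaptivity cannot be avoided when the oracle is a subroutine whose answers determine the next failure. With total time $m^{1+O(\epsilon)}$, Chuzhoy [6] obtained stretch $(\log m)^{2^{O(1/\epsilon)}}$ in this setting. Chuzhoy and Zhang [7] improved it to $(\log\log n)^{2^{O(1/\epsilon^3)}}$. Haeupler, Long and Saranurak [14] reached the constant $2^{\mathrm{poly}(1/\epsilon)}$. This leaves an exponential gap between the two kinds of adversary, and the following question.

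*Is stretch polynomial in $1/\epsilon$ possible against an adaptive adversary?*

### 1.1 New Results

**All-pairs approximate distances under adaptive failures.** We answer the question affirmatively. Our oracle has stretch $O(\epsilon^{-3}\log(1/\epsilon))$ and processes any sequence of vertex and edge failures in $O(mn^\epsilon)$ total time. The adversary may see all past random bits. The precise statement is Theorem 5.4.

The oracle is randomized and reports distances, not paths. The oracle of [14] is deterministic, reports paths, allows insertions and has worst-case update time. Our improvement is in the stretch only, and it does not reach the linear stretch of [5].

**A core of small diameter that survives many failures.** A single center is fragile, so we replace it by a large vertex set of small diameter, called a core. The diameter is certified by a sparse graph whose edges stand for short paths of $G$. That graph is built by a cut-matching game, introduced by Khandekar, Rao and Vazirani [16]. Haeupler, Hübotter and Ghaffari [12] gave a multiway version with an entropy potential that yields constant diameter. Its fast implementation [11] is recursive and loses a factor exponential in $1/\epsilon$.

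Theorem 4.5 gives a fast version with diameter $O(1/\epsilon^2)$. It rests on a dichotomy. Either a short power of the current random walk is already spread out, or a linear sketch of some power yields a coloring that retains much information about the start of the walk. One round of matchings erases this information, and it lengthens the walk by only one step.

**Ideas taken from earlier work.** Robust cores, capacity doubling and hop reduction by balls around clusters come from Bernstein, Probst Gutenberg and Saranurak [4]. Sections 3 and 5.2 adapt their arguments. The carving in Section 5.1 is a form of the ball growing of Awerbuch and Peleg [2]. Section 4 uses four known devices: entropy increments of random walks (see [3]), coupling by exponential clocks [19], sketching by random rescaling [1], and dependent random choice [10]. The entropy potential for cut-matching games goes back to [15].

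## 2. Preliminaries

We first simplify the graph. Discard isolated vertices. Replace each vertex of degree $D$ by a path on $D$ vertices with unit weights, attach one original edge to each of these vertices, and multiply the original weights by $2m$. Represent each original vertex by one vertex of its path. A simple path uses fewer than $2m$ unit edges, so distances between distinct original vertices are multiplied by a factor between $2m$ and $4m$. A vertex failure is simulated by deleting its original edges.

From now on $G$ has $N=2m$ vertices and maximum degree three, and undergoes edge deletions. We use the following notation.

- $k\ge2$ is a fixed integer and $B=\lceil N^{1/k}\rceil$. We multiply all weights by $B$.
- Exponents in $B^{O(1)}$ and constants in stretch bounds are absolute. Other constants may depend on $k$. We assume that $N$ is large in terms of $k$.
- $\delta_H$ is the current distance in a graph $H$, and $\delta=\delta_G$.
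- $Ball_H(S,R)=\{v:\delta_H(S,v)\le R\}$. The subscript is omitted for $G$.
- The *diameter* of a vertex set is always measured in the current $G$.
- *With high probability* means with probability $1-N^{-\omega(1)}$. Logarithms are binary.

We use two published deterministic algorithms. All weights and radii below are $N^{O(1)}$.

**Fact 2.1** ([4]). *In an undirected graph with $m'$ edges and weights in $[1,W]$ undergoing edge deletions, $(3/2)$-approximate distances from a fixed source to all vertices can be maintained explicitly in total time $m'^{\,1+o(1)}\log W$.*

Let $H$ be a subgraph of $G$ that loses edges, and let $S$ be a shrinking set of its vertices. Join a new source to $S$ by edges of weight $R$, and discard a vertex once its estimate exceeds $3R$. This maintains a shrinking set $\mathrm{Apx}(H,S,R)$ with
$$Ball_H(S,R)\subseteq \mathrm{Apx}(H,S,R)\subseteq Ball_H(S,2R)$$
in total time $O(|V(H)|\,B)$.

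**Fact 2.2** ([6], with parameter $1/k$). *Given a radius $r$, one can maintain a family of vertex sets, called clusters, in total time $NB^{O(1)}$ under edge deletions, with the following properties.*

1. *Once created, a cluster only loses vertices.*
2. *Every cluster has diameter at most $\alpha r$, where $\alpha=(\log N)^{2^{O(k)}}$ is an integer.*
3. *For each vertex $x$, a designated cluster containing $Ball(x,r)$ is maintained.*
4. *Each vertex belongs to at most $\mu=N^{o(1)}$ clusters over the whole run.*

The factor $\alpha$ will not enter our stretch.

We write $\mathsf H$ for entropy and $I$ for mutual information. Besides Fano's inequality we need two standard bounds, which also hold conditionally on a further variable. The first is
$$I(X;Y')\ge I(X;Y)-\mathsf H(Y\mid Y'). \tag{1}$$
For the second, suppose an event has probability $p$ under the joint law of $X,Y$, and probability $q$ when $X,Y$ are drawn independently. Data processing gives
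$$I(X;Y)\ge p\log(1/q)-1. \tag{2}$$

## 3. Routes with few hops

A short path may have many edges, and so many points of failure. We first replace paths by connections that depend on few vertices, losing only an absolute constant in length.

Fix a positive multiple $\lambda$ of $B$, and put $\tau=\lambda/B$. A *bag* is a vertex set with a fixed *length*. The length is a positive multiple of $\tau$ and always bounds the diameter of the bag. Once created, a bag only loses vertices. A *route* is a sequence $x_0,S_1,x_1,\dots,S_t,x_t$ in which bag $S_i$ contains $x_{i-1}$ and $x_i$. Its length is the sum of the lengths of its bags, and so is at least $\delta(x_0,x_t)$.

The two ends of each edge form a bag, whose length is the weight rounded up to a multiple of $\tau$. This bag is emptied when the edge is deleted.

For the other bags, run Fact 2.2 with the radii $r_j=2\tau\alpha^j$, for $0\le j\le k$. Note that $r_k\le\lambda$. Let $C_j(x)$ be the cluster designated for $x$ at radius $r_j$. Let $\sigma(C)$ be $|C|$ rounded down to a power of two. Whenever
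$$\sigma(C_{j+1}(x))\le B\,\sigma(C_j(x)) \tag{3}$$
holds for some $x$ and $j<k$, we *activate* the pair $(C,C')=(C_j(x),C_{j+1}(x))$, unless it is already active.

At that moment $C\subseteq Ball(x,r_{j+1})\subseteq C'$. Let $H$ be the subgraph induced by the present vertices of $C'$. From then on, maintain $\mathrm{Apx}(H,C,r_{j+1})$ as $G$ loses edges and $C$ loses vertices. Since $C$ has diameter at most $r_{j+1}$, this set is a bag of length $5r_{j+1}$.

**Lemma 3.1.** *At all times, every vertex $x$ has a radius $R\in[2\tau,\lambda]$ and a bag of length $5R$ containing $Ball(x,R)$.*

*Proof.* If (3) failed for all $j$, then $|C_k(x)|>B^k\ge N$. So it holds for some $j$, and the corresponding pair is active. Put $R=r_{j+1}$. The vertex $x$ lies in the source set $C$. The set $Ball(x,R)$ contains the shortest paths from $x$ to its members, and lies in $C'\subseteq V(H)$. Hence it lies in the bag. ∎

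**Theorem 3.2.** *The bags can be maintained deterministically in total time $NB^{O(1)}$, and have the following properties.*

1. *Each vertex belongs to at most $B^2$ bags over the whole run.*
2. *Every path $P$ of length at most $\lambda$ has a fixed set of at most $2B+2$ vertices, its* checkpoints. *Whenever $P$ is present in $G$, its ends are joined by a route of length at most $15\lambda$ whose vertices are all checkpoints.*

*Proof.* Fix a cluster $C'$ and a value $\sigma$ of its rounded size. Every $C$ activated with $C'$ during this period has at least $\sigma/B$ vertices. They lie in the set that $C'$ was at the start of the period, which has fewer than $2\sigma$ vertices. By Fact 2.2(4), there are at most $2B\mu$ such activations.

A vertex therefore lies in $O(kB\mu^2\log N)$ of the graphs $H$, and in at most three edge bags. This proves part 1 and bounds the cost of the sets $\mathrm{Apx}$. Condition (3) is rechecked for $x$ only when a designated cluster of $x$ changes identity or rounded size, which fits the time bound.

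For part 2, let $pos(x)$ be the distance along $P$ from its start to $x$. The checkpoints are the ends of $P$ and the ends of each edge of $P$ across which $\lfloor pos/\tau\rfloor$ increases. There are at most $B$ such edges. Two consecutive checkpoints at least $\tau$ apart are joined by an edge of $P$.

From a checkpoint $x$, use the bag of Lemma 3.1 to move to the last checkpoint $x'$ with $pos(x')\le pos(x)+R$. If $x'$ is the end of $P$, stop. This last move costs at most $5\lambda$. Otherwise let $g$ be the gap from $x'$ to the next checkpoint.

- If $g<\tau$, we have advanced more than $R-\tau\ge R/2$ at cost $5R$.
- If $g\ge\tau$, also take the next edge, at cost at most $2g$. We have advanced at least $\max(R,g)$ at cost at most $5R+2g$.

In both cases the cost is at most ten times the advance. The total is at most $15\lambda$. ∎

## 4. A core that survives many failures

We now solve a sub-problem that does not involve $G$. We are given a set $T$ of $M\le N$ *terminals*, where $M$ is a positive multiple of $B$. We are also given a *matcher*. It takes two subsets of $T$ of size $M/B$, which may overlap, and returns an arbitrary bijection between them. The returned pairs are called *links*.

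Later, an adversary *breaks* links one at a time. Using few calls to the matcher, we want to maintain a large set of terminals that are pairwise joined by a few unbroken links.

### 4.1 Erasing a color

Fix a partition of $T$ into $B$ equal *blocks*. A coloring $\chi:T\to[B]$ is *balanced* if its classes have equal size. Given such a coloring, call the matcher on each of the $B^2$ pairs consisting of a color class and a block.

Every terminal is now the tail of one link into each block, and the head of one link from each class. Let $Q_\chi$ be the transition matrix that follows a uniformly random outgoing link. It is doubly stochastic. Moreover, if the tail is uniform within any one color class, then the head is uniform on $T$.

The algorithm keeps a product $A$ of such matrices, initially the identity. Let $X_0,X_1,\dots$ be the Markov chain with transition matrix $A$ and uniform $X_0$. The *gain* of $\chi$ is $I(X_0;\chi(X_1))$.

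**Lemma 4.1.** *Replacing $A$ by $AQ_\chi$ decreases $I(X_0;X_1)$ by at least the gain of $\chi$.*

*Proof.* Let $Y$ result from one $Q_\chi$-step out of $X_1$, and put $c=\chi(X_1)$. Then $Y$ is independent of $c$, so
$$I(X_0;c\mid Y)=\mathsf H(c)-\mathsf H(c\mid X_0,Y)\ge I(X_0;c).$$
By data processing and the chain rule,
$$I(X_0;X_1)\ge I(X_0;Y,c)\ge I(X_0;Y)+I(X_0;c). \qquad∎$$

Initially $I(X_0;X_1)=\log M\le k\log B$. We shall only use colorings of gain at least $\frac14\log B$. Hence $A$ never has more than $4k$ factors. The powers $A^i$ with $i\le40k$ have at most $J=160k^2$ factors, and can be applied to a vector in $O(MB)$ time.

### 4.2 Finding a coloring with large gain

For $0\le i<40k$, write $p_v$ for row $v$ of $A^i$. The procedure $\mathrm{Color}(i)$ is as follows.

1. For each $z\in T$, independently draw an exponential variable $e_z$ of rate one and a uniform value $h(z)\in[B]$.
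2. For all $v\in T$ and $c\in[B]$, compute $Y_c(v)=\sum_{z:h(z)=c}p_v(z)/e_z$. Let $\chi'(v)$ be the color maximizing $Y_c(v)$.
3. Sort $T$ by $\chi'$ and cut the list into $B$ equal intervals. These are the classes of the balanced coloring $\chi$.

Step 2 takes $B$ matrix-vector products. Another $B$ products give the gain of $\chi$.

For the analysis, let $y(v)$ be the terminal $z$ minimizing $e_z/p_v(z)$. For each fixed $v$, the terminal $y(v)$ has law $p_v$, and the minimum is exponential with rate one. We first show that the sketch recovers $h(y(v))$.

**Lemma 4.2.** *For every $v$, we have $\Pr[\chi'(v)\ne h(y(v))]=o(1)$.*

*Proof.* Put $L=\log N$ and $a_z=p_v(z)/e_z$. Let $a'\ge a''$ be the two largest of the values $a_z$, with $a''=0$ if only one is positive.

The variable $1/a'$ is exponential with rate one. By memorylessness, $1/a''-1/a'$ is conditionally exponential with rate at most one. With probability $1-o(1)$, the first is at most $L$ and the second is at least $1/L$. In that case
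$$a'-a''\ge g:=1/(2L^3).$$
With probability at least $1-1/N$, all $e_z$ are at least $N^{-2}$. Also $\mathbb E[e_z^{-1};\,e_z\ge N^{-2}]=O(L)$. Markov's inequality gives $\sum_z a_z\le L^2$ with probability $1-o(1)$.

Fix the variables $e_z$ so that both bounds hold. The color $h(y(v))$ has sum at least $a'$. Suppose another color has sum $Y>a'-g/2$. Its largest term is at most $a''$. Summing over ordered pairs of distinct terminals of that color gives
$$\sum a_za_{z'}\ge Y(Y-a'')\ge g^2/4.$$
Over the choice of $h$, the expected sum of $a_za_{z'}$ over all equally colored pairs is at most $L^4/B$. So such a color exists with probability at most $4L^4/(Bg^2)=o(1)$. ∎

Call a doubly stochastic matrix on $T$ *spread* if its entries of value at most $B/M$ sum to at least $M/10$. The next lemma is the heart of the construction.

**Lemma 4.3.** *For some $i<40k$, either $A^{i+1}$ is spread, or $\mathrm{Color}(i)$ has gain at least $\frac14\log B$ with probability at least $1/9$.*

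*Proof.* Let
$$I_i=I(X_0;X_i)=\log M+\mathbb E\log A^i(X_0,X_i).$$
We have $I_0\le k\log B$ and $I_{40k}\ge0$. Choose $i<40k$ with $I_i-I_{i+1}\le\frac1{40}\log B$, and suppose that $A^{i+1}$ is not spread. Let $q_x$ be row $x$ of $A^{i+1}$, and put $Z=X_{i+1}$.

*One step changes likelihoods little.* Let $\ell=\log\big(p_{X_1}(Z)/q_{X_0}(Z)\big)$. By stationarity, $\mathbb E\ell=I_i-I_{i+1}$. Since $\mathbb E\,2^{-\ell}\le1$, the negative part of $\ell$ has expectation at most one. Markov's inequality, applied to the positive part, gives
$$\Pr\big[p_{X_1}(Z)>B^{1/4}q_{X_0}(Z)\big]\le \tfrac1{10}+o(1). \tag{4}$$
As $A^{i+1}$ is not spread,
$$\Pr\big[q_{X_0}(Z)\le B/M\big]<\tfrac1{10}. \tag{5}$$

*The start of the walk predicts the color.* Let $\omega$ denote the random choices of step 1, which are independent of the chain. Define
$$\Lambda(x)=\{z:\ e_z\le B^{1/2}q_x(z)\ \text{ and }\ q_x(z)>B/M\}.$$
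The triple $(X_0,X_1,y(X_1))$ has the same law as $(X_0,X_1,Z)$. Moreover $e_{y(v)}\le B^{1/4}p_v(y(v))$ except with probability $o(1)$. Together with (4) and (5), this gives
$$\Pr[y(X_1)\in\Lambda(X_0)]\ge\tfrac45-o(1)\ge\tfrac34 .$$

Now let $X'$ be uniform and independent of $X_0$ and $\omega$. Then $y(X')$ is uniform and independent of $X_0$. A row $q_x$ has fewer than $M/B$ entries above $B/M$, so $\Pr[y(X')\in\Lambda(X_0)]\le1/B$. Also $\mathbb E|\Lambda(x)|\le B^{1/2}$, and $h$ is independent of the variables $e_z$. Therefore
$$\Pr[h(y(X'))\in h(\Lambda(X_0))]\le B^{-1}+B^{-1/2}\le2B^{-1/2}.$$
Apply (2), conditionally on $\omega$, to the event that the color lies in $h(\Lambda(X_0))$. We obtain
$$I\big(X_0;h(y(X_1))\mid\omega\big)\ge\tfrac38\log B-O(1).$$

*Passing to the computed coloring.* Lemma 4.2 and Fano's inequality give
$$\mathsf H\big(h(y(X_1))\mid\chi'(X_1),\omega\big)=o(\log B).$$
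For fixed $\omega$, the pair $(\chi',\chi)$ takes fewer than $2B$ values, while $\chi(X_1)$ is uniform on $B$ values. Hence $\mathsf H(\chi'(X_1)\mid\chi(X_1),\omega)\le1$.

Two applications of (1) show that the expected gain of $\chi$ is at least $(\frac38-o(1))\log B\ge\frac13\log B$. The gain never exceeds $\log B$. It is therefore at least $\frac14\log B$ with probability at least $1/9$. ∎

### 4.3 Extracting a core from a spread walk

Let $W=A^{i+1}$, and put $\eta=1/(20B)$ and $\theta=\eta^2/300$. Define
$$\Gamma(x)=\{z:W(x,z)\ge1/(20M)\}.$$
The *overlap* of $x$ and $w$ is $|\Gamma(x)\cap\Gamma(w)|/M$. We call $x$ and $w$ *friends* if their overlap is at least $\theta$. The procedure $\mathrm{Extract}(W)$ is as follows.

1. Choose a uniform $z\in T$ and compute $U=\{x:z\in\Gamma(x)\}$. Fail if $U$ is empty.
2. Compute $B^5$ independent random columns of $W$, to be used for estimating overlaps. Draw $B$ independent uniform samples from $U$.
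3. Let $K_0$ consist of those $x\in U$ whose estimated overlap is at least $2\theta$ with at least $85\%$ of the samples. Succeed if $|K_0|\ge\eta M/4$.

This takes $MB^{O(1)}$ time.

**Lemma 4.4.** *With high probability, every $x\in K_0$ is a friend of at least $\frac45|U|$ members of $U$. If $W$ is spread, the procedure succeeds with probability $\Omega(B^{-2})$.*

*Proof.* By Hoeffding's inequality, with high probability all overlaps are estimated within $\theta$. Similarly, for each $x$ and each threshold $t\in\{\theta,3\theta\}$, the fraction of $U$ having overlap at least $t$ with $x$ is matched by the samples within $1/20$. This proves the first claim. It also shows that $K_0$ contains every $x\in U$ whose overlap is at least $3\theta$ with $90\%$ of $U$.

Suppose $W$ is spread. Entries below $1/(20M)$ sum to at most $M/20$. So the entries in $[1/(20M),B/M]$ sum to at least $M/20$, and there are at least $\eta M^2$ of them. Consequently $\mathbb E|U|^2\ge\eta^2M^2$.

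Let $b$ count the ordered pairs in $U$ with overlap below $3\theta$. A pair lies in $U$ with probability equal to its overlap, so $\mathbb Eb\le3\theta M^2$. The variable $|U|^2-50b$ thus has expectation at least $\eta^2M^2/2$, and is at most $M^2$. With probability at least $\eta^2/4$, it is at least $\eta^2M^2/4$.

In that event $|U|\ge\eta M/2$ and $b\le|U|^2/50$. At most a fifth of $U$ then has overlap below $3\theta$ with more than a tenth of $U$. Hence $|K_0|\ge\frac45|U|\ge\eta M/4$. ∎

The complete construction repeats the following trial. For every $i<40k$, run $\mathrm{Extract}(A^{i+1})$ and $\mathrm{Color}(i)$. If an extraction succeeds, stop and keep its $W$, $U$ and $K_0$. Otherwise, if some coloring $\chi$ has gain at least $\frac14\log B$, call the matcher and replace $A$ by $AQ_\chi$.

By Lemmas 4.3 and 4.4, each trial stops or adds a factor with probability $\Omega(B^{-2})$, whatever happened before. At most $4k$ factors are added. So $O(B^3)$ trials suffice with high probability.

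No exact real arithmetic is needed. The entries of $W$ are multiples of $B^{-J}$ and fit in $O(k)$ words. Lemma 4.2 was proved with a margin of $g/2$, and the bound on the gain has slack. Thus $O(\log N)$-bit approximations of the exponential variables and logarithms suffice.

### 4.4 Handling broken links

The matrix $W$ describes a walk along $J'\le J$ links. Let $f(x)$ be the probability that the walk from $x$ uses a broken link. We maintain an approximation of $f$.

Put $\gamma=\theta/(100J)$ and $\hat f_{J'}=0$. For $t<J'$, consider the $B$ links out of $v$ in step $t+1$. Give a link the value $1$ if it is broken, and otherwise the value of $\hat f_{t+1}$ at its head. Let $\hat f_t(v)$ be the average of these values, rounded down to a multiple of $\gamma$. Backward induction gives
$$f(x)-\theta/100\le\hat f_0(x)\le f(x).$$
Each $\hat f_t(v)$ only increases, so it changes at most $1/\gamma$ times. Each change affects $B$ averages. The total cost is $MB^{O(1)}$.

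The *core* is the shrinking set $K=\{x\in K_0:\hat f_0(x)\le\theta/100\}$.

**Theorem 4.5.** *With at most $4kB^2$ calls to any matcher, and $MB^{O(1)}$ further time in total, we can construct and maintain a shrinking set $K\subseteq T$. With high probability, the following hold for every set of at most $M/B^3$ broken links.*

1. $|K|\ge M/(160B)$.
2. *Any two members of $K$ are joined by at most $640k^2$ unbroken links, with directions ignored.*

*Proof.* From a uniform start, each step uses any given link with probability at most $1/(MB)$. Hence $\sum_xf(x)\le JM/B^4$. The number of terminals with $f(x)>\theta/100$ is therefore $O(M/B^2)$, which is at most $\eta M/10$. Only these terminals can leave $K_0$, so $|K|\ge\eta M/8$. This proves part 1.

Let $x,x'\in K$. Both have $f\le\theta/50$. They have at least $\frac35|U|>\eta M/10$ common friends, so some common friend $w$ has $f(w)\le\theta/100$.

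Each $z\in\Gamma(x)$ that is not reached by an unbroken walk from $x$ contributes at least $1/(20M)$ to $f(x)$. There are thus at most $0.4\,\theta M$ such $z$. The same bound holds for $w$. Since $|\Gamma(x)\cap\Gamma(w)|\ge\theta M$, some terminal is reached by unbroken walks from both.

So $x$ and $w$ are joined by at most $2J$ unbroken links, and so are $x'$ and $w$. The total is at most $4J=640k^2$. The random event used here is that of Lemma 4.4, which does not depend on the links that are broken. ∎

## 5. All-pairs oracle avoiding any number of failed vertices

Fix a scale $d$ of the form $B2^i$. Put
$$\rho=2(\lceil2k\ln k\rceil+1)\,d,\qquad\lambda=2\rho,$$
and maintain the bags of Theorem 3.2 for this $\lambda$. Our aim is to give every vertex $u$ a *serving set* that contains $Ball(u,d)$ and has diameter $O(k^2\rho)$.

### 5.1 Regions and their cores

A *region* is a subgraph $H$ of $G$ together with a set of *clients* in $V(H)$. Its vertex set is fixed, and $s=|V(H)|$ is its *size*. It loses the edges deleted from $G$, and some others described below. Each vertex is a client of exactly one region, and we keep the following invariant.

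**C:** every path of $G$ of length at most $d$ that starts at a client of $H$ lies in $H$.

Initially the only region is $G$, and all vertices are its clients. In a region of size $s<B^2$, client $u$ is served by $\mathrm{Apx}(H,\{u\},d)$. This set has diameter at most $4d$, and the cost for the region is $O(sB^3)$.

A larger region keeps several *live cores*. Each is built by Theorem 4.5 on
$$M=B\lfloor s/B^2\rfloor\ge s/(2B)$$
terminals. Section 5.2 will ensure that the ends of an unbroken link are within distance $15\lambda$ in $G$. A core is *retired* as soon as more than $M/B^3$ of its links are broken. A live core therefore has diameter at most $9600k^2\lambda$.

For each live core $K$ we maintain the *inner set* $\mathrm{Apx}(H,K,\rho)$ and the *outer set* $\mathrm{Apx}(H,K,3\rho)$. A client in the inner set may be served by the outer set. By **C**, the outer set contains the client's ball of radius $d$. Its diameter is at most $9600k^2\lambda+12\rho$.

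After a failure we update the bags, links, cores and sets. A client that is new, or has left its inner set, or whose core has retired, looks for a live core whose inner set contains it.

Suppose a client $v$ finds none. Run Dijkstra's algorithm from $v$ in $H$, and let $n_j=|Ball_H(v,2jd)|$. For $j=0,1,\dots$, stop at the first of the following rules that applies.

- **Build.** If $n_{j+1}\ge s/B$, build a core on any $M$ vertices of $Ball_H(v,2(j+1)d)$, and serve $v$ by it.
- **Carve.** Otherwise, if $n_{j+1}^{1+1/k}\le n_js^{1/k}$, create a child region from the subgraph of $H$ induced by $Ball_H(v,2(j+1)d)$. Transfer to it all clients in $Ball_H(v,(2j+1)d)$. Then delete from $H$ all edges touching $Ball_H(v,2jd)$.

Carving preserves **C** in both regions, by the triangle inequality. Its deletions may leave other clients unserved. We continue until all clients are served.

**Lemma 5.1.** *The search stops at radius at most $\rho$. The sizes of all regions ever created sum to $O(kNB)$. A region has at most $320B^2$ live cores at any time.*

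*Proof.* Put $y_j=\log(s/n_j)$. If neither rule applies at $j$, then
$$\log B<y_{j+1}<y_j/(1+1/k).$$
Since $y_0\le k\log B$, this can happen for at most $2k\ln k$ values of $j$. That proves the first claim. In particular, $v$ lies in the inner set of a core built for it.

The balls $Ball_H(v,2jd)$ of different carvings in $H$ are disjoint, because their vertices become isolated and cease to be clients of $H$. So the sizes $s'$ of the children of $H$ satisfy
$$\sum s'^{\,1+1/k}\le s^{1+1/k}.$$
Each generation of regions therefore has total size at most $N^{1+1/k}$. A child has size below $s/B$, so there are at most $k+1$ generations.

When a core is built for $v$, every live core is at distance more than $\rho$ from $v$ in $H$. Hence live cores are disjoint. Each has at least $M/(160B)\ge s/(320B^2)$ vertices. ∎

### 5.2 Implementing the matcher

Each vertex $x$ of a region has a *capacity* $\kappa(x)$ in that region. It is initially $1$ and is never reset. During one call to the matcher, the *load* of $x$ is the number of routes chosen in this call that contain $x$. A vertex is *saturated* if its load equals its capacity.

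The matcher repeatedly chooses a route of length at most $15\lambda$ from an unmatched vertex of the first set to an unmatched vertex of the second. The route must use only unsaturated vertices of $V(H)$, without repetition. Its ends become a link. When no such route remains, there are two cases.

- If at most $M/B^6$ vertices on each side are unmatched, pair them arbitrarily and return. These links are *fake*, and count as broken from the start.
- Otherwise, double the capacity of every saturated vertex and continue. We call this a *doubling*.

A real link breaks when a vertex on its route leaves a bag adjacent to it on the route. Until then, its ends are within distance $15\lambda$, as promised.

To find routes, make one copy of each vertex of $V(H)$, and of each bag restricted to $V(H)$, for every accumulated length $0,\tau,\dots,15\lambda$. The incidences define an acyclic graph of size $O(sB^3)$. Between doublings, the usable vertices and targets only decrease. So depth-first searches that permanently discard dead ends find all the routes in $sB^{O(1)}$ time. Repeated vertices are removed by shortcutting.

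**Lemma 5.2.** *Over the life of a region there are $B^{O(1)}$ doublings, and $\sum_x\kappa(x)\le sB^{O(1)}$.*

*Proof.* Say that an ordered pair $(a,b)$ *takes part* in a doubling if $a$ and $b$ are then unmatched in the first and second set, respectively. More than $(M/B^6)^2$ pairs take part in each doubling.

Fix a pair, and consider the last doubling so far in which it took part. Both vertices were then within distance $\rho$ of one client in $H$. So $H$ contained a path $P$ of length at most $\lambda$ between them. Since $G$ only loses edges, $P$ was also present at all earlier times.

By Theorem 3.2(2), some checkpoint of $P$ was saturated in every doubling in which the pair took part. Loads never exceed $M$, so a capacity doubles $O(\log N)$ times. The pair therefore takes part in $O(B\log N)$ doublings. The total number of doublings is at most
$$O(B\log N)\cdot s^2/(M/B^6)^2=B^{O(1)}.$$
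A doubling increases the total capacity by at most the total load. There are at most $M/B$ routes, each with at most $15B+1$ vertices, so this increase is $O(M)$. ∎

**Lemma 5.3.** *A region builds $B^{O(1)}$ cores over its whole life.*

*Proof.* A core has at most $4kB^2\cdot M/B^6\le M/(2B^3)$ fake links. So more than $M/(2B^3)$ real links break before it retires.

Let $\kappa(x)$ denote the final capacity of $x$. The vertex $x$ leaves a bag at most $B^2$ times. Each time, at most $320B^2$ cores are live, and each has at most $4kB^2\kappa(x)$ links through $x$. By Lemma 5.2, at most $sB^{O(1)}$ real links break in total. Since $M\ge s/(2B)$, only $B^{O(1)}$ cores retire. Lemma 5.1 bounds the number that remain. ∎

### 5.3 Running time and queries

By Theorem 4.5 and Lemmas 5.2 and 5.3, all cores of a region, with their links and inner and outer sets, cost $sB^{O(1)}$ time. Inner sets only shrink, so a client is attached to each core at most once. Reassigning clients thus also costs $sB^{O(1)}$.

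A search ending in Build costs $O(s\log N)$. A search ending in Carve costs $O(\log N)$ per vertex of the child. Each edge keeps a list of the regions containing it, and each vertex-bag incidence keeps a list of the links using it. These lists forward the failures within the same bounds. By Lemma 5.1, one scale costs $NB^{O(1)}$ time.

The only random choices are those of Section 4. Each is made afresh for a matrix that is already fixed, and its guarantee holds whatever the history. There are polynomially many such choices. So all guarantees hold together with high probability, even if the adversary sees every past random bit.

**Query answering.** Run the construction for the $O(\log N)$ scales $d=B,2B,4B,\dots$, until $d$ exceeds the total edge weight. Let $\Delta=O(k^3\log k)$ be such that all serving sets at scale $d$ have diameter at most $\Delta d$.

Store the vertex set of each region in a deterministic static dictionary, which takes $O(s\log s)$ time to build and has constant lookup time [8]. Store serving sets as bit arrays over their regions. We can then test in constant time whether $v$ lies in the serving set of $u$ at scale $d$. A positive test implies $\delta(u,v)\le\Delta d$. A negative test implies $\delta(u,v)>d$.

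For $u\ne v$, report infinity if the test at the largest scale is negative. Otherwise, binary search finds a positive scale $d$ such that either $d=B$ or scale $d/2$ is negative. All weights are at least $B$, so in both cases
$$d/2<\delta(u,v)\le\Delta d.$$
Report $\Delta d$. Undoing the transformation of Section 2 loses another factor of two. Finally, choose $k=\Theta(1/\epsilon)$ so that all the $B^{O(1)}$ and logarithmic factors together are $O(n^\epsilon)$. We have proved the following.

**Theorem 5.4.** *Fix $\epsilon\in(0,1/2]$. Let $G$ be an undirected graph with $n$ vertices, $m$ edges and integer weights in $[1,n^{O(1)}]$, undergoing any sequence of vertex and edge failures. There is a randomized data structure that answers a distance query between any two surviving vertices in $O(\log\log n)$ worst-case time, with stretch*
$$O\big(\epsilon^{-3}\log(1/\epsilon)\big).$$
*Preprocessing and all failures together take $O(n+mn^\epsilon)$ time. With high probability, the time bound holds and all answers are correct. This remains true against an adaptive adversary who sees the entire state of the data structure.*

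**Future work.** **(i)** Can the stretch be reduced to $O(1/\epsilon)$, as it can against an oblivious adversary? **(ii)** A core certifies that two walks have a common endpoint without identifying it. Can paths of stretch $\mathrm{poly}(1/\epsilon)$ be reported within similar bounds? **(iii)** Can Theorem 4.5 be made deterministic? This would derandomize the whole oracle.
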